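\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\usepackage[british]{babel}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Norm}{N}
\newcommand\FF{\mathbb{F}}
\newcommand\PP{\mathbb{P}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\RR{\mathbb{R}}
\newcommand\Aff{\mathbb{A}}
\newcommand\Af{\mathbf{A}^{\infty}}
\newcommand\cR{\mathcal{R}}
\newcommand\eps{\varepsilon}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[lemma]{Example}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}

\begin{document}

\title[Pell conics and integral points]{Pell conics and integral points on intersections of two quadrics}
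\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study integral solutions of two simultaneous quadratic equations. We prove the integral Hasse principle and strong approximation for smooth systems in at least $7$ variables with unbounded real locus. We also show, without Schinzel's hypothesis, that the Brauer--Manin obstruction controls integral points on the affine Ch\^atelet surfaces $x^2-ay^2=P(t)$ with $P$ cubic. In particular, an irreducible cubic polynomial is a sum of two squares infinitely often unless a congruence prevents this. The proofs use Pell's equation to imitate $p$-adic lines by conics defined over $\QQ$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Pairs of quadratic equations}
Let $X\subset\Aff^n$ be a smooth affine variety over $\QQ$ and let $\Af$ be the ring of finite adeles. We say that $X$ satisfies \emph{strong approximation} if $X(\QQ)$ is dense in $X(\Af)$. The equations of $X$ then have a solution in $\ZZ$ as soon as they have one in every $\ZZ_p$, and this remains true after imposing congruence conditions. If $X$ has positive dimension and $X(\Af)\neq\emptyset$, then $X(\RR)$ must be unbounded for this to hold.

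For one quadric the problem is classical: by theorems of Eichler and Kneser, strong approximation holds for indefinite quadrics in at least $4$ variables (see \cite{CTX09}). For two quadrics there is no group action to exploit. The circle method in the form of Birch \cite{Bir62} requires $14$ variables. For homogeneous equations this was lowered to $11$ by Munshi \cite{Mun15} and to $10$ by Li, Rydin Myerson and Vishe \cite{LMV24}, who reach $9$ under the generalised Lindel\"of hypothesis. Strong approximation for affine cones over intersections of two quadrics is studied in \cite{WXZ24}. Our first theorem treats arbitrary quadratic polynomials in $7$ variables.

\begin{theorem}\label{thm:quadrics}
Let $n\geq7$ and let $\overline X\subset\PP^n_\QQ$ be a smooth complete intersection of two quadrics which is transversal to the hyperplane at infinity. Let $X=\overline X\cap\Aff^n$ and assume that $X(\RR)$ is unbounded. Then $X$ satisfies strong approximation.
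\end{theorem}

This is the range in which Heath-Brown \cite{HB18} proved the Hasse principle for \emph{rational} points on $\overline X$. We do not assume that there is a rational point at infinity. For pairs of forms we obtain the following.

\begin{corollary}\label{cor:forms}
Let $q_1,q_2$ be integral quadratic forms in $n\geq7$ variables such that $q_1=q_2=0$ is a smooth complete intersection in $\PP^{n-1}$ with a real point. Let $m_1,m_2\in\ZZ$ satisfy $\det(m_2q_1-m_1q_2)\neq0$. If the system
$$q_1(x)=m_1,\qquad q_2(x)=m_2$$
is soluble in $\ZZ_p$ for every prime $p$, then it has infinitely many solutions in $\ZZ$.
\end{corollary}

For comparison, Heath-Brown and Pierce \cite{HBP17} handle \emph{almost all} locally represented pairs $(m_1,m_2)$ when $n\geq5$.

\subsection{Affine Ch\^atelet surfaces}
Let $a\in\QQ^*$ be a non-square, let $P\in\QQ[t]$ be separable, and consider
\begin{equation}\label{eqn:Y}
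Y:\quad x^2-ay^2=P(t)\ \subset\Aff^3.
\end{equation}
For $\deg P\leq4$ the rational points on $Y$ are understood, by work of Colliot-Th\'el\`ene, Sansuc and Swinnerton-Dyer \cite{CTSSD87}. Much less is known about integral points once $\deg P\geq3$. The fibres of $t$ are torsors under a torus, so they fail strong approximation and the fibration method of \cite{CTH16} does not apply. Berg \cite{Ber17} studied the Brauer groups of these surfaces. Gundlach \cite{Gun13} and Mitankin \cite{Mit18} obtained local-global principles for special families under Schinzel's hypothesis, and there are results on average over $P$ in \cite{BR20,BST22}. We settle the cubic case unconditionally.

\begin{theorem}\label{thm:Chatelet}
Let $Y$ be as in \eqref{eqn:Y} with $\deg P=3$, and let $Y(\RR)^+$ be the unique unbounded connected component of $Y(\RR)$. For a compact open set $\Omega\subset Y(\Af)$ the following are equivalent.
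\begin{enumerate}
\item There are infinitely many rational points in $\Omega$.
\item The rational points in $\Omega$ are Zariski dense in $Y$.
\item Some point of $\Omega\times Y(\RR)^+$ is orthogonal to $\Br Y$.
\end{enumerate}
\end{theorem}

If $P$ is irreducible and only the coordinate $t$ is required to be integral, then the obstruction disappears.

\begin{corollary}\label{cor:cubic}
Let $K$ be a quadratic field and $P\in\ZZ[t]$ an irreducible cubic polynomial. Then $P(t)$ is a norm from $K$ for infinitely many $t\in\ZZ$ if and only if, for every prime $p$, there is $t\in\ZZ_p$ for which $P(t)$ is a non-zero norm from $K\otimes\QQ_p$.
\end{corollary}

\begin{example}
Let $P\in\ZZ[t]$ be an irreducible cubic with no fixed prime divisor congruent to $3$ modulo $4$. Then $P(t)$ is a sum of two squares for infinitely many $t\in\ZZ$ if and only if one of its values has the form $2^j(4m+1)$ with $m\in\ZZ$. This applies for instance to $2t^3+1$ and to $t^3-3t+1$.
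\end{example}

Iyer \cite{Iye25} obtained infinitely many such values, with a quantitative lower bound, for certain monic cubics of negative discriminant. Grechuk and Agbanwa \cite{GA26} treat certain cubic and quartic polynomials by a tangent construction. For split cubics, the basic result is Hooley's theorem \cite{Hoo73} that $t$, $t+h$ and $t+k$ are infinitely often all sums of two squares.

\subsection{From weak to strong approximation}
Both theorems are deduced from the next result. We call a pair $(f,g)$ of quadratic forms \emph{regular} if, over an algebraic closure and in suitable coordinates,
\begin{equation}\label{eqn:diagonal}
f=\sum_{i=1}^n x_i^2,\qquad g=\sum_{i=1}^n\lambda_ix_i^2,
\end{equation}
where the $\lambda_i$ take at least three values and no value occurs more than twice.

\begin{theorem}\label{thm:main}
Let $(f,g)$ be a regular pair over $\QQ$ in $n\geq6$ variables and let
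$$X:\quad f(x)=0,\quad g(x)=1\ \subset\Aff^n.$$
Assume that $f$ has Witt index at least $2$ over $\QQ$, and that $f$ and $g$ have a non-singular common real zero. If $X$ has a rational point and satisfies weak approximation, then it satisfies strong approximation.
\end{theorem}

\begin{remark}
The proofs give no asymptotic formula for the number of integral points. They do not cover quartic $P$ in \eqref{eqn:Y}, or ground fields other than $\QQ$.
\end{remark}

\subsection{Methodology and structure of the paper}
Weak approximation gives a rational point $x$ with the required behaviour at finitely many primes, and the task is to clear its denominators. A line through $x$ defined over $\QQ$ would allow us to change $x$ at one prime $\ell$ without disturbing it at the others. Chen and Zhu \cite{CZ18} use affine lines for strong approximation over function fields. In our setting such lines are only available over $\QQ_\ell$.

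We replace an $\ell$-adic line by a nearby rational conic $A^2-\delta w^2B^2=1$, with $w$ divisible by a high power of $\ell$, and move along it using a unit of $\QQ(\sqrt\delta)$. Pell conics are a known source of Zariski dense sets of integral points \cite{Beu99,HT01}. For approximation one must also control the order of the unit modulo $w$. We keep $\delta$ fixed, and arrange that no prime factor of $w$ is $\ell$-adically too close to $\pm1$.

In \S\ref{sec:pairs} we collect facts on pairs of quadratic forms. Our $w$ will be a value of a binary quartic form, and its prime factors are dealt with in \S\ref{sec:quartic}. The conics are constructed in \S\ref{sec:Pell}, and Theorem~\ref{thm:main} is proved in \S\ref{sec:main}. We deduce Theorem~\ref{thm:quadrics} in \S\ref{sec:quadrics}, and Theorem~\ref{thm:Chatelet} and Corollary~\ref{cor:cubic} in \S\ref{sec:Chatelet}.

\subsection{Notation and terminology}
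We write $f(u,v)$ for the symmetric bilinear form with $f(u,u)=f(u)$. A common zero $v$ of $f$ and $g$ is \emph{non-singular} if $f(v,\cdot)$ and $g(v,\cdot)$ are linearly independent.

A pair $(f,g)$ in $m$ variables is \emph{smooth} if $\det(sf+tg)$ is non-zero and has no repeated factor. In that case all non-zero common zeros are non-singular and every member of the pencil has corank at most $1$. For $m\geq4$ the condition says exactly that $f=g=0$ is a smooth complete intersection in $\PP^{m-1}$, which is then geometrically integral. If $(f,g)$ is smooth, $m\geq 3$ and $f$ is non-degenerate, then $(f,g)$ is regular with distinct $\lambda_i$, and the pair $(f,g+cw^2)$ in $m+1$ variables is smooth for all $c\neq0$.

For $X\subset\Aff^n$ we put $X(\ZZ_p)=X(\QQ_p)\cap\ZZ_p^n$. A \emph{box} is a product $\Omega=\prod_p\Omega_p$ of non-empty open sets $\Omega_p\subset X(\QQ_p)$, with $\Omega_p=X(\ZZ_p)$ for almost all $p$. Strong approximation means that every box contains a rational point. Weak approximation always includes the real place.

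\section{Pairs of quadratic forms}\label{sec:pairs}

\subsection{General points}
Let $(f,g)$ be a regular pair in $n$ variables over a field of characteristic not $2$. For $v\neq0$ let $v^\perp$ be the kernel of $f(v,\cdot)$. In the coordinates \eqref{eqn:diagonal} put
$$\Phi_v(t)=\sum_iv_i^2\prod_{j\neq i}(t-\lambda_j).$$
We write $\doteq$ for equality up to a non-zero factor independent of $t$. The formula for a bordered determinant gives
\begin{equation}\label{eqn:hyperplane}
\det\big((tf-g)|_{v^\perp}\big)\doteq\Phi_v(t).
\end{equation}

Suppose that $f(v)=0$ and that $f(v,\cdot)$ and $g(v,\cdot)$ are independent. Let $V_v$ be the intersection of their kernels, and put
$$W_v=\begin{cases}V_v,&\text{if }g(v)\neq0,\\ V_v/\langle v\rangle,&\text{if }g(v)=0.\end{cases}$$
This space has dimension $n-2$ or $n-3$ respectively, and $f,g$ induce forms on it. On $v^\perp$ the linear form $(tf-g)(v,\cdot)$ equals $-g(v,\cdot)$ and has kernel $V_v$. Hence $(v^\perp,tf-g)$ is isometric to the orthogonal sum of $W_v$ and either $\langle v\rangle$ or a hyperbolic plane, and
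\begin{equation}\label{eqn:W}
\det\big((tf-g)|_{W_v}\big)\doteq\Phi_v(t).
\end{equation}

\begin{definition}
Such a vector $v$ is \emph{general} if $f$ is non-degenerate on $W_v$ and the pair $(f,g)$ on $W_v$ is smooth.
\end{definition}

Let $X=\{f=0,\,g=1\}$ and $Z=\{f=g=0\}\subset\Aff^n$. The two linear forms are independent at every point of $X$, so $X$ is smooth.

\begin{lemma}\label{lem:general}
The general points form dense open subsets of $X$ and of $Z$.
\end{lemma}
\begin{proof}
At a singular zero $v\in Z$ we have $\Phi_v=0$. So by \eqref{eqn:W}, a point of $X$ (resp.\ $Z$) is general if and only if $\Phi_v$ is separable of degree $n-2$ (resp.\ $n-3$). This is an open condition.

Let $\mu_1,\dots,\mu_r$ be the distinct values of the $\lambda_i$. Then $\Phi_v$ is the product of the factors $t-\mu_k$ for the repeated values and of
$$R_v(t)=\sum_k\Big(\sum_{\lambda_i=\mu_k}v_i^2\Big)\prod_{j\neq k}(t-\mu_j)=f(v)t^{r-1}+\Big(g(v)-f(v)\sum_k\mu_k\Big)t^{r-2}+\cdots.$$
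The map $v\mapsto R_v$ to the space of polynomials of degree less than $r$ is flat. The variety $X$ is the preimage of the monic polynomials of degree $r-2$, and $Z$ is the preimage of the polynomials of degree at most $r-3$. In both spaces, the separable polynomials of the largest possible degree which vanish at no $\mu_k$ are dense. Flat maps are open, so the preimages are dense as well.
\end{proof}

\subsection{Points over finite fields}
Recall that a quadratic form $h$ of rank $\rho\geq 1$ on $\FF_p^m$, with $p$ odd, satisfies
\begin{equation}\label{eqn:count}
\#\{h=1\}=p^{m-1}+O(p^{m-1-\lfloor\rho/2\rfloor}),\quad
\#\{h=0\}=p^{m-1}+O(p^{m-\lceil\rho/2\rceil}).
\end{equation}
In this subsection implied constants depend only on $n$.

\begin{lemma}\label{lem:hyperplane}
Let $(f,g)$ be a regular pair over $\QQ$ with $n\geq6$. For all sufficiently large $p$ and all $x\in X(\QQ_p)$, there is $y\in X(\ZZ_p)$ with $f(x,y)=0$.
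\end{lemma}
\begin{proof}
Let $H$ be the reduction modulo $p$ of the lattice $x^\perp\cap\ZZ_p^n$. It is a hyperplane in $\FF_p^n$, of dimension $m=n-1$. On $H$ the form $f$ and all but $O(1)$ of the forms $g+sf$ have rank at least $n-2\geq4$. The others have rank at least $n-4\geq2$. If $N$ is the number of solutions of $f=0$, $g=1$ in $H$, then
$$\sum_{s\in\FF_p}\#\{g+sf=1\}=pN+\#\{f\neq0\}.$$
Thus $N=p^{m-2}+O(p^{m-3})$ by \eqref{eqn:count}. If a member of the pencil has a solution $y$ in its radical on $H$, then evaluating at $y$ shows that the member is $f$. The radical of $f$ on $H$ has dimension at most $1$, so at most two solutions are singular. Any other solution lifts by Hensel's lemma.
\end{proof}

\begin{lemma}\label{lem:lines}
Let $n\geq7$ and let $p$ be large in terms of $n$. Let $(F,G)$ be a smooth pair over $\FF_p$ in $x_0,\dots,x_n$ whose restriction $(f,g)$ to $x_0=0$ is smooth, with $F$ and $f$ non-degenerate. Let $z\neq0$ be a common zero with $z_0=0$. Then the system
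$$F(y)=G(y)=F(z,y)=G(z,y)=0$$
has a solution with $y_0=1$ at which its Jacobian in $y_1,\dots,y_n$ has rank $4$.
\end{lemma}
\begin{proof}
Let $W$ be the space $W_z$ for the pair $(F,G)$. It has dimension $m=n-2\geq5$. As the $\lambda_i$ are distinct we have $\Phi_z\neq0$, so by \eqref{eqn:W} all but $O(1)$ members of the pencil are non-degenerate on $W$. For distinct members $h,h'$, the form $h$ on the kernel of $h'(z,\cdot)$ is the sum of $h|_W$ and a hyperbolic plane. So every member has corank at most $2$ on $W$.

The number $N$ of common zeros in $W$ satisfies
$$\sum_{h\in\PP^1(\FF_p)}\#\{h=0\}=p^m+pN,$$
whence $N=p^{m-2}+O(p^{m-3})$ by \eqref{eqn:count}. The hyperplane $y_0=0$ in $W$ is the space $W_z$ for $(f,g)$, and the same count shows that it contains $O(p^{m-3})$ common zeros. The singular zeros lie in the radicals of the degenerate members, so there are $O(p^2)$ of them. Hence some non-singular zero has $y_0=1$. The four differentials are independent there and vanish on $y$, so they remain independent on $y_0=0$.
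\end{proof}

\section{Prime factors of binary quartic forms}\label{sec:quartic}

The next lemma finds values of a quartic form which are divisible by a high power of $\ell$, and whose prime factors avoid the classes $\pm1$ modulo a much smaller power of $\ell$.

\begin{lemma}\label{lem:quartic}
Let $\ell$ be a prime, let $w\in\ZZ[s,t]$ be a non-zero quartic form, and let $\alpha\in\ZZ_\ell\setminus\QQ$ satisfy $w(\alpha,1)=0$. For every integer $C\geq0$ there are $s,t\in\ZZ$, not both divisible by $\ell$, such that
\begin{enumerate}
\item $w(s,t)\neq0$ and $j:=v_\ell(s-\alpha t)>C$;
\item no prime factor of $w(s,t)$ is congruent to $\pm1$ modulo $\ell^{j-C}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose that this fails for some $C$. Let $u_k$ be a shortest non-zero vector of the lattice $\Lambda_k=\{(s,t)\in\ZZ^2:s\equiv\alpha t\bmod\ell^k\}$. Minkowski's theorem gives $|u_k|\ll\ell^{k/2}$. As $\alpha$ is irrational, a non-zero multiple of a fixed primitive vector which lies in $\Lambda_k$ has length $\gg\ell^k$. Hence $u_k$ and $u_{k+1}$ are linearly independent for infinitely many $k$. We consider only these $k$, and define integral quartic forms
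$$G_k(a,b)=\ell^{-k}w(au_k+bu_{k+1}).$$

Fix $(a,b)\in\ZZ^2\setminus\{0\}$, and let implied constants depend on everything except $k$. Write $au_k+bu_{k+1}=\ell^e(s,t)$ with $s,t$ not both divisible by $\ell$. Then $e\leq k/2+O(1)$ and $j=v_\ell(s-\alpha t)\geq k-e$. So $s/t\to\alpha$ as $k\to\infty$, and (1) holds for large $k$. By our supposition, $w(s,t)$ has a prime factor $q\equiv\pm1\bmod\ell^{j-C}$. It is also divisible by $\ell^j$, and therefore
$$\ell^{2k-2e}\ll\ell^jq\leq|w(s,t)|\ll\ell^{2k-4e}.$$
Thus $e=O(1)$ and $q\gg\ell^k$. As $G_k(a,b)\ll\ell^k$, we have $G_k(a,b)=cq$ for a non-zero integer $c=O(1)$, and so
$$G_k(a,b)\equiv\pm c\bmod\ell^{k-O(1)}.$$
We have shown that every $\ell$-adic limit point of the sequence $G_k(a,b)$ is a non-zero integer.

On the other hand, we may write $au_k+bu_{k+1}=(\alpha T_k+\ell^kL_k,T_k)$, where $L_k$ and $T_k$ are linear forms in $(a,b)$ over $\ZZ_\ell$. Taylor expansion gives
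$$G_k\equiv\kappa L_kT_k^3\bmod\ell^k,\qquad\kappa=\frac{\partial w}{\partial s}(\alpha,1).$$
Along a subsequence, the $G_k$ converge to a form $G=\kappa LT^3$ with $L,T$ linear. By the previous paragraph, $G$ takes a non-zero integer value at every point of $\ZZ^2\setminus\{0\}$. In particular it has rational coefficients. But a zero of multiplicity at least $3$ of a non-zero rational quartic form is rational. This is a contradiction.
\end{proof}

\section{Approximating lines by Pell conics}\label{sec:Pell}

\subsection{Set-up}
Let $f,g$ and $X$ be as in Theorem~\ref{thm:main}. If $x\in X$ and $d\in W_x$ is a non-zero vector with $f(d)=0$, then $X$ contains the curve
\begin{equation}\label{eqn:conic}
C_{x,d}=\{Ax+Bd:A^2+g(d)B^2=1\}.
\end{equation}
When $g(d)=0$ this is a pair of parallel lines, and every line in $X$ through $x$ arises in this way. For $x\in X(\QQ)$ we have $(W_x,f)\cong(x^\perp/\langle x\rangle,f)$. So $f$ is non-degenerate and isotropic on $W_x$, and the variety of such $d$ satisfies weak approximation.

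Let $\cR$ be the set of general points $x\in X(\QQ)$ for which some non-zero $d\in W_x\otimes\RR$ has $f(d)=0$ and $g(d)\leq0$. As the pair on $W_x$ is smooth, there is then also such a $d$ with $g(d)<0$. If $x,d$ are rational and $g(d)\leq0$, then $g$ is not positive definite on the plane $\langle x,d\rangle$. Hence every general rational point of $C_{x,d}$ lies in $\cR$.

\subsection{Conics with a constant splitting field}
We now find a one-parameter family of conics \eqref{eqn:conic} whose points at infinity are all defined over one real quadratic field, and which degenerates near a given $\ell$-adic line. We use the tangent construction familiar from proofs of unirationality for intersections of two quadrics.

\begin{lemma}\label{lem:family}
Let $x\in\cR$, let $\ell$ be a prime, and let $\mathcal N\subset W_x\otimes\QQ_\ell$ be an open set containing a non-zero common zero $d_\ell$ of $f$ and $g$. Then there are a positive non-square integer $\delta$ and polynomials $d(s)\in\ZZ[s]^n$ and $0\neq w(s)\in\ZZ[s]$, of degree at most $4$, such that
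\begin{equation}\label{eqn:family}
d(s)\in W_x,\qquad f(d(s))=0,\qquad g(d(s))=-\delta w(s)^2
\end{equation}
identically in $s$. Moreover there are $\alpha\in\ZZ_\ell$ and $b\in\QQ_\ell$ with $w(\alpha)=0$ and $0\neq b\,d(\alpha)\in\mathcal N$.
\end{lemma}
\begin{proof}
Let $U=W_x\oplus\QQ$, with coordinates $(d,w)$; it has dimension $n-1\geq5$. For $\delta\neq0$ put $Q_1=f(d)$ and $Q_2=g(d)+\delta w^2$. Suppose that, over some field, we are given $\delta$ and vectors $P,\xi,\eta,\zeta$ such that
\begin{gather}
Q_1(P)=Q_2(P)=0,\label{eqn:P}\\
Q_1(P,\xi)=Q_2(P,\xi)=0,\qquad Q_1(\xi)\neq0,\label{eqn:xi}\\
H(P,\eta)=H(\xi,\eta)=0,\qquad H(P,\zeta)=0,\label{eqn:eta}
\end{gather}
where $H=Q_1(\xi)Q_2-Q_2(\xi)Q_1$. Define
$$u=\eta+s\zeta,\qquad e=H(u)\xi-2H(\xi,u)u,\qquad\gamma(s)=Q_1(e)P-2Q_1(P,e)e.$$
Since $H(\xi)=0$ we have $H(e)=0$. Also $H(P)=H(P,e)=0$, so $H(\gamma)=0$. Since $Q_1(P)=0$ we have $Q_1(\gamma)=0$. Thus $\gamma(s)=(d(s),w(s))$ has degree at most $4$ and satisfies \eqref{eqn:family}. If the $w$-coordinate of $P$ is zero and that of $\xi$ is $\omega$, then
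\begin{equation}\label{eqn:expansion}
\gamma(0)=H(\eta)^2Q_1(\xi)P,\qquad w(s)=4\omega H(\eta)H(\xi,\zeta)Q_1(P,\eta)\,s+O(s^2).
\end{equation}

We first choose such data over $\QQ_\ell$. The pair on $W_x$ is smooth, so by Lemma~\ref{lem:general} we may assume that $d_\ell$ is general for this pair. Then there is $v\in W_x\otimes\QQ_\ell$ with $f(d_\ell,v)=g(d_\ell,v)=0$ and $f(v)\neq0$. Let $\delta\in\QQ_\ell^*$ be a non-square, and put $P=(d_\ell,0)$ and $\xi=(v,\omega)$. We choose $\omega\neq0$ so that
$$H=f(v)(g+\delta w^2)-(g(v)+\delta\omega^2)f$$
is non-degenerate. Let $N$ be the $H$-orthogonal complement of the totally isotropic plane $\langle P,\xi\rangle$. As $\dim U\geq5$, the form $H$ is non-zero on $N$. So is $Q_1(P,\cdot)$. Indeed, otherwise $Q_1(P,\cdot)=c_1H(P,\cdot)+c_2H(\xi,\cdot)$; evaluating at $(0,1)$ gives $c_2=0$, and then $d_\ell$ is a singular zero. We may thus choose $\eta\in N$ with $H(\eta)Q_1(P,\eta)\neq0$. Finally choose $\zeta$ with $H(P,\zeta)=0$ and $H(\xi,\zeta)\neq0$. By \eqref{eqn:expansion}, the polynomial $w(s)$ has a simple zero at $0$, and $d(0)$ is a non-zero multiple of $d_\ell$.

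Next we approximate these data by rational data with $\delta>0$. By the implicit function theorem, \eqref{eqn:P} has $\ell$-adic solutions $(d',w')$ arbitrarily close to $P$ with $w'\neq0$. Since $x\in\cR$, weak approximation gives a rational $d''\in W_x$ close to $d'$ with $f(d'')=0$ and $g(d'')<0$. Take $w''\in\QQ$ close to $w'$. We replace $P$ by $(d'',w'')$ and $\delta$ by $-g(d'')/w''^2$, which is positive and still a non-square in $\QQ_\ell$. The equations \eqref{eqn:xi} and \eqref{eqn:eta} are independent linear equations for $\xi$, $\eta$ and $\zeta$ in turn, so these vectors can be approximated as well.

For sufficiently close approximations, Hensel's lemma shows that the new $w(s)$ has a zero $\alpha$ near $0$, and a non-zero multiple of $d(\alpha)$ lies in $\mathcal N$. Rescaling makes $\delta$, $d$ and $w$ integral.
\end{proof}

\subsection{Moving a point at one prime}

\begin{proposition}\label{prop:move}
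Let $x\in\cR$, let $\ell$ be an odd prime, and let $\Omega$ be a box with $x\in\Omega_p$ for all $p\neq\ell$. Assume that a line in $X_{\QQ_\ell}$ joins $x$ to a point $y\in\Omega_\ell$. Then $\Omega$ contains a point of $\cR$.
\end{proposition}
\begin{proof}
We may assume that $y\neq x$ and, after shrinking $\Omega_2$, that all points of $\Omega_2$ are general. Choose an integer $M$ prime to $\ell$ such that, for every $p\neq\ell$, all points of $X(\QQ_p)$ in $x+M(\ZZ_px+\ZZ_p^n)$ lie in $\Omega_p$. It suffices to find $0\neq d\in W_x\cap\ZZ^n$ with $f(d)=0$ and $g(d)\leq0$, and a point of $C_{x,d}$ satisfying
\begin{equation}\label{eqn:goal}
Ax+Bd\in\Omega_\ell,\qquad A-1,\,B\in M\ZZ[1/\ell].
\end{equation}

Apply Lemma~\ref{lem:family} with $d_\ell=y-x$, taking $\mathcal N$ so small that $x+b\,d(\alpha)\in\Omega_\ell$. If $\alpha\in\QQ$, let $d$ be a non-zero integral multiple of $d(\alpha)$ and let $A=1$. Then \eqref{eqn:goal} can be satisfied because $M\ZZ[1/\ell]$ is dense in $\QQ_\ell$.

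Assume now that $\alpha\notin\QQ$, and view $d$ and $w$ as binary quartic forms. Lemma~\ref{lem:quartic} with $C=i$ gives pairs $(s_i,t_i)$ for $i\geq1$. Put $d_i=d(s_i,t_i)$ and $w_i=w(s_i,t_i)$. Then $t_i$ is an $\ell$-adic unit, $t_i^{-4}d_i\to d(\alpha)$, and
\begin{equation}\label{eqn:gain}
v_\ell(w_i)-\max_{q\mid Mw_i}v_\ell(q^2-1)\to\infty,
\end{equation}
where $q$ runs over primes.

Let $\eps\in\ZZ[\sqrt\delta]$ be a unit of norm $1$ and infinite order with $\eps\equiv1\bmod\ell$. Its $\ell$-adic logarithm is non-zero and has trace zero, so it equals $\nu\sqrt\delta$ with $\nu\in\QQ_\ell^*$. Let $N_i$ be the order of $\eps$ modulo the prime-to-$\ell$ part of $Mw_i$. The exponent of $(\ZZ[\sqrt\delta]/q^e)^*$ divides $q^2-1$ times a power of $q$. Hence \eqref{eqn:gain} gives $v_\ell(w_i/N_i)\to\infty$. For large $i$ we therefore have $bw_i/(\nu t_i^4)\in N_i\ZZ_\ell$, and we can choose $m_i\in N_i\ZZ$ such that
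$$m_i\nu t_i^4/w_i\to b\quad\text{in }\QQ_\ell.$$
Define rational numbers $A_i,B_i$ by
$$\eps^{m_i}=A_i+B_iw_i\sqrt\delta.$$
Taking norms and using \eqref{eqn:family}, we see that $A_ix+B_id_i\in C_{x,d_i}$. As $N_i\mid m_i$, both $A_i-1$ and $B_i$ lie in $M\ZZ[1/\ell]$. Finally $m_i\to0$ in $\ZZ_\ell$ and $\eps^{m_i}=\exp(m_i\nu\sqrt\delta)$, so $A_i\to1$ and $B_iw_i=m_i\nu(1+o(1))$ in $\QQ_\ell$. Thus
$$A_ix+B_id_i\to x+b\,d(\alpha),$$
and \eqref{eqn:goal} holds for large $i$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

Let $\Omega$ be a box. Let $S$ be a finite set of primes, containing $2$, outside of which $\Omega_p=X(\ZZ_p)$ and Lemma~\ref{lem:hyperplane} applies. We first find a rational point with the correct behaviour at $S$. We then move its denominators to large primes at which lines are available, and finally remove them.

\subsection{The real place and small primes}
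By assumption and Lemma~\ref{lem:general} there is a general point $z\in Z(\RR)$. The zeros of $f$ span $z^\perp$, because $f$ has Witt index at least $2$. So there is a real $u\in z^\perp$ with $f(u)=0$ and $g(z,u)\neq0$. On the plane $\langle z,u\rangle$ the form $f$ vanishes and $g$ is hyperbolic. Any point $x$ of this plane with $g(x)=1$ has the following property:
\begin{itemize}
\item[$(*)$] there is a real $d\in W_x$ with $f(d)=0$ and $g(d)=-1$, such that $x+d$ is a general point of $Z$.
\end{itemize}
This is an open condition on $x\in X(\RR)$. By weak approximation we may fix a general $x\in X(\QQ)$ which satisfies $(*)$ and lies in $\Omega_p$ for all $p\in S$.

Let $S_1$ be the finite set of primes $p\notin S$ at which $x$ is not integral. For $p\in S_1$, Lemma~\ref{lem:hyperplane} gives $y_p\in X(\ZZ_p)$ with $f(x,y_p)=0$. Write $y_p=A_px+d_p$ with $d_p\in W_x\otimes\QQ_p$. Then $f(d_p)=0$, and $d_p\neq0$ since $y_p\neq\pm x$.

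Choose a rational $d\in W_x$ with $f(d)=0$ and $\delta:=-g(d)>0$, close to $d_p$ for all $p\in S_1$. By the implicit function theorem, the conic $C=C_{x,d}$ then meets $X(\ZZ_p)$ for every $p\in S_1$. Its points at infinity are given by
$$z_\pm=\tfrac12\big(x\pm d/\sqrt\delta\big)\in Z.$$
We may assume that both are general. To see this, note that the projectivisation of $Z\cap x^\perp$ is defined by the smooth pair $(f,g+w^2)$ on $W_x\oplus\langle x\rangle$. It is thus a geometrically integral double cover of the quadric $f=0$ in $\PP(W_x)$. It has a general point by $(*)$, so its remaining points lie over a proper closed subset of that quadric, which $d$ can avoid.

\subsection{Large primes}

\begin{lemma}\label{lem:large}
For all sufficiently large $\ell$, each non-integral point $x'\in C(\QQ_\ell)$ has an open neighbourhood in $X(\QQ_\ell)$ all of whose points are joined to $X(\ZZ_\ell)$ by lines in $X_{\QQ_\ell}$.
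\end{lemma}
\begin{proof}
For $z=z_\pm$ consider the system
\begin{equation}\label{eqn:Yz}
f(y)=0,\quad g(y)=1,\quad f(z,y)=0,\quad g(z,y)=0.
\end{equation}
It defines the product of $\Aff^1$ and the variety $\{f=0,\,g=1\}\subset W_z$. As $z$ is general and $\dim W_z\geq3$, the pair $(f,g-w^2)$ is smooth in at least $4$ variables. Hence \eqref{eqn:Yz} is a smooth, geometrically integral complete intersection over $\QQ(\sqrt\delta)$. By the Lang--Weil estimates \cite{LW54}, it has a non-singular solution modulo all but finitely many primes of this field.

Let $\ell$ be large and let $x'=Ax+Bd\in C(\QQ_\ell)$ be non-integral. From $A^2-\delta B^2=1$ we see that $\delta$ is a square in $\QQ_\ell$, and that the numbers $A\pm B\sqrt\delta$ are $\pi$ and $\pi^{-1}$, in some order, with $\pi\in\ell\ZZ_\ell$. Since
$$x'=(A+B\sqrt\delta)z_++(A-B\sqrt\delta)z_-,$$
we have $\pi x'\equiv z\bmod\ell$ for one of $z=z_\pm$. Let $u\in X(\QQ_\ell)$ be any point with $\pi u\equiv z\bmod\ell$. The system
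$$f(y)=0,\quad g(y)=1,\quad f(\pi u,y)=0,\quad g(\pi u,y)=\pi$$
reduces to \eqref{eqn:Yz} modulo $\ell$, so it has a solution $y\in\ZZ_\ell^n$ by Hensel's lemma. Then $f(u,y)=0$ and $g(u,y)=1$, which means that the line through $u$ and $y$ lies in $X$.
\end{proof}

\subsection{Conclusion}
Let $S_2\supset S\cup S_1$ be a finite set containing the primes excluded in Lemma~\ref{lem:large}. The conic $C$ contains $x$ and meets every $\Omega_p$. By weak approximation on $C$, there is a general point $x'\in C(\QQ)$ with $x'\in\Omega_p$ for all $p\in S_2$. It lies in $\cR$, as $\delta>0$.

Let $\ell_1,\dots,\ell_r$ be the primes outside $S_2$ at which $x'$ is not integral, and let $\Omega'_{\ell_i}$ be the neighbourhoods of $x'$ given by Lemma~\ref{lem:large}. Let $\Omega^{(j)}$ be the box obtained from $\Omega$ by replacing $\Omega_{\ell_i}$ with $\Omega'_{\ell_i}$ for all $i>j$. Then $x'\in\Omega^{(0)}$. If $\Omega^{(j-1)}$ meets $\cR$, then so does $\Omega^{(j)}$, by Proposition~\ref{prop:move} with $\ell=\ell_j$. Hence $\Omega=\Omega^{(r)}$ contains a rational point. \qed

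\section{Intersections of two quadrics}\label{sec:quadrics}

In this section we prove Theorem~\ref{thm:quadrics}. We use the following results on a smooth complete intersection of two quadrics in $\PP^m$.
\begin{enumerate}
\item[(a)] Over $\QQ$ it satisfies the Hasse principle if $m\geq7$. This is \cite{CTSSD87} for $m\geq8$ and \cite{HB18} for $m=7$.
\item[(b)] Over $\QQ$ it satisfies weak approximation if $m\geq6$ and it has a rational point \cite[Thm.~3.11]{CTSSD87}.
\item[(c)] Over $\QQ_p$ it has a point over an extension of degree at most $2$ if $m\geq4$ \cite{CV23}.
\end{enumerate}
We may assume that $X(\Af)\neq\emptyset$. By (a) and (b), the variety $X$ has a rational point and satisfies weak approximation.

\subsection{Choosing a quadric}
The next lemma is a step in the proofs of (a) in \cite{HB18,CT24}. We include the argument for convenience.

\begin{lemma}\label{lem:index}
The pencil defining $\overline X$ contains a non-degenerate form over $\QQ$, of Witt index at least $3$, whose restriction to $x_0=0$ is non-degenerate.
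\end{lemma}
\begin{proof}
For almost all $p$, every member of the pencil can be scaled to have rank at least $7$ modulo $p$, and so contains three hyperbolic planes over $\QQ_p$. By the Hasse--Minkowski theorem and weak approximation on $\PP^1$, it suffices to find a non-degenerate member of index at least $3$ over each completion.

Over $\RR$, follow a path in the pencil from a form to its negative. The number of positive eigenvalues changes by one at each degenerate member, so some member has index $\lfloor(n+1)/2\rfloor$.

Over $\QQ_p$, a non-degenerate form in $n+1\geq8$ variables has index at least $3$ unless $n=7$ and its determinant is a square. If the pencil has a degenerate member over $\QQ_p$, then the determinant has a simple zero and hence takes a non-square value. So assume that $n=7$ and that no member over $\QQ_p$ is degenerate. Let $v$ be a general common zero over $\QQ_p$. By (c), the intersection of two quadrics in $\PP(W_v)=\PP^4$ has a rational or a quadratic point. Some member of the pencil contains a tangent line at the rational point, or the line joining the quadratic point to its conjugate. This member vanishes on a subspace of dimension $3$ containing $v$.
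\end{proof}

Let $F$ be such a form and let $G$ be a second member of the pencil. Their restrictions $f,g$ to $x_0=0$ are a smooth pair, by transversality. After a translation we have $F=f-cx_0^2$ with $c\neq0$. In the arguments of $F$ and $G$, we identify a point $x\in\Aff^n$ with $(1,x)$ and a direction $u$ with $(0,u)$.

For $x\in X$ let $T_x=\{u:f(x,u)=0\}$. Then $F$ is the orthogonal sum of $f|_{T_x}$ and a hyperbolic plane. So for rational $x$, the form $f|_{T_x}$ is non-degenerate of index at least $2$.

\begin{lemma}\label{lem:Tx}
\begin{enumerate}
\item The pair $(f,g)$ on $T_x$ is smooth for all $x$ in a dense open subset of $X$.
\item It has a non-singular real zero for all $x$ in a non-empty open subset of $X(\RR)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) By \eqref{eqn:hyperplane} we need $\Phi_x$ to be separable for some $x\in X(\overline\QQ)$. The map $x\mapsto\Phi_x$ is finite from the quadric $f=c$ to the space of polynomials of degree $n-1$ with leading coefficient $c$. The inseparable polynomials form an irreducible subvariety $D$ of dimension $n-2=\dim X$. If $X$ maps into $D$, then it maps onto $D$.

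Consider the polynomials $c(t-\mu)\prod_{j\geq3}(t-\lambda_j)$ as $\mu$ varies. Their preimage is the smooth conic $x_1^2+x_2^2=c$, $x_3=\dots=x_n=0$, and exactly $n-2\geq5$ of them lie in $D$. So $G$ would vanish at finitely many points of this conic, but at more than four. This is impossible.

(2) As $X(\RR)$ is unbounded, $f$ and $g$ have a common real zero $z\neq0$. The form $f$ is non-degenerate and indefinite on $z^\perp/\langle z\rangle$. Hence the real points are Zariski dense in the irreducible quadric $\{x\in z^\perp:f(x)=c\}$. The affine function $G(x,z)$ is non-constant on $z^\perp$, since $z$ is non-singular. So the quadric has a real point $x$ such that $G(x,z)\neq0$ and
$$f(x,\cdot),\quad f(z,\cdot),\quad g(z,\cdot)$$
are linearly independent. Replacing $x$ by $x+sz$ preserves all of this, and $G(x+sz)=G(x)+2sG(x,z)$ vanishes for some $s$. We obtain $x\in X(\RR)$ such that $z$ is a non-singular zero on $T_x$. Such a zero persists for nearby $x$.
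\end{proof}

\subsection{Proof of Theorem \ref{thm:quadrics}}
Let $\Omega$ be a box. Let $S$ be a finite set of primes outside of which $\Omega_p=X(\ZZ_p)$ and the reductions of $F,G$ satisfy the hypotheses of Lemma~\ref{lem:lines}. Choose $x\in X(\QQ)$ which lies in $\Omega_p$ for all $p\in S$, is general for the pair $(F,G)$, and satisfies both parts of Lemma~\ref{lem:Tx}.

The hyperplane $G(x,\cdot)=0$ in $T_x$ is isomorphic to the space $W_x$ for $(F,G)$. On it $f$ is non-degenerate and isotropic, and $g$ is not a multiple of $f$. So it contains a rational vector $u_0$ with $f(u_0)=0$ and $m:=g(u_0)\neq0$. Put
$$X'=\{u\in T_x:f(u)=0,\ g(u)=m\}.$$
The projective closure of $X'$ is a smooth intersection of two quadrics in $\PP^{n-1}$ containing $u_0$, so it satisfies weak approximation by (b). Theorem~\ref{thm:main}, applied to $(f,g/m)$ on $T_x$, shows that $X'$ satisfies strong approximation.

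For $u\in X'$ we have $F(x+su)=0$ and $G(x+su)=2sG(x,u)+ms^2$. Thus there is a morphism
$$\psi:X'\to X,\qquad u\mapsto x-\frac{2G(x,u)}{m}\,u.$$
It remains to show that the open set $\psi^{-1}(\Omega)\subset X'(\Af)$ is non-empty. At all primes with $x\in\Omega_p$ we take $u_0$, since $\psi(u_0)=x$.

At each of the finitely many other primes $p$ we have $p\notin S$, and $x$ is not integral. Choose $\pi\in p\ZZ_p$ such that $z=\pi(1,x)$ is a primitive vector in $\ZZ_p^{n+1}$. By Lemma~\ref{lem:lines} and Hensel's lemma, for every $\kappa\in p\ZZ_p$ there is $y\in X(\ZZ_p)$ with $F(z,y)=0$ and $G(z,y)=\kappa$. Then
$$y-x\in T_x\otimes\QQ_p,\qquad f(y-x)=0,\qquad g(y-x)=-2\kappa/\pi.$$
Choose $\kappa$ with $-2\kappa/\pi\in m\QQ_p^{*2}$. A multiple $u$ of $y-x$ then lies in $X'(\QQ_p)$, and $\psi(u)=y\in\Omega_p$. \qed

\medskip
Corollary~\ref{cor:forms} follows, as its determinant condition ensures that the pair $(q_1-m_1x_0^2,\,q_2-m_2x_0^2)$ is smooth.

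\section{Ch\^atelet surfaces}\label{sec:Chatelet}

\subsection{Set-up}
Let $Y$ be as in Theorem~\ref{thm:Chatelet} and let $c$ be the leading coefficient of $P$. Put
$$K=\QQ(\sqrt a),\qquad L=\QQ[t]/(P),\qquad M=L\otimes K.$$
Let $\theta\in L$ be the class of $t$, and let a bar denote the conjugation of $M/L$. For $\beta\in L^*$ we define quadratic forms $\tau,f,g$ on the $6$-dimensional space $M$ by
$$\beta\zeta\bar\zeta=\tau(\zeta)-g(\zeta)\theta+f(\zeta)\theta^2,$$
and we let $X_\beta=\{f=0,\,g=1\}$. Thus $X_\beta$ is the variety $t-\theta=\beta\zeta\bar\zeta$.

Let $\theta_1,\theta_2,\theta_3$ be the roots of $P$. Over $\overline\QQ$ there are coordinates $u_i,v_i$ in which the three components of $\beta\zeta\bar\zeta$ are $u_iv_i$. Lagrange interpolation gives
$$f=\sum_i\frac{c\,u_iv_i}{P'(\theta_i)},\qquad g=\sum_i(\theta_1+\theta_2+\theta_3-\theta_i)\frac{c\,u_iv_i}{P'(\theta_i)}.$$
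Hence $(f,g)$ is regular.

If $\gamma\in K^*$ satisfies $\gamma\bar\gamma=c\Norm_{L/\QQ}(\beta)$, then
\begin{equation}\label{eqn:torsor}
t=\tau(\zeta),\qquad x+y\sqrt a=\gamma\Norm_{M/K}(\zeta)
\end{equation}
defines a morphism $X_\beta\to Y$. Over $\overline\QQ$, and up to scaling, it sends a solution of $u_iv_i=t-\theta_i$ to $(t,u_1u_2u_3,v_1v_2v_3)$. At most one of the $t-\theta_i$ vanishes, so this is a torsor under the torus $\{\zeta\bar\zeta=1,\ \Norm_{M/K}\zeta=1\}$. One such pair is $(\beta,\gamma)=(c,c^2)$. By Hilbert's Theorem 90 for $M$, every twist of this torsor is again of the form \eqref{eqn:torsor}.

\subsection{Strong approximation on the torsors}
Let $Y^c$ be a smooth compactification of $Y$. By \cite[Thm.~8.11]{CTSSD87}, its rational points are dense in its Brauer--Manin set. The group $\Br Y^c$ is contained in the group generated by $\Br\QQ$ and the quaternion algebras $(a,P_i(t))$, where $P_i$ runs over the irreducible factors of $P$ \cite[\S7.1]{Sko01}.

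\begin{proposition}\label{prop:torsor}
Assume that $c\Norm_{L/\QQ}(\beta)$ is a norm from $K$, and that $\beta\zeta\bar\zeta=c$ is soluble in $M\otimes\RR$. Then $X_\beta$ satisfies strong approximation.
\end{proposition}
\begin{proof}
We may assume that $X_\beta(\Af)\neq\emptyset$. A real solution of $\beta\zeta\bar\zeta=c$ is a common zero of $f$ and $g$, and it is non-singular since every $u_iv_i$ is non-zero. Also $X_\beta(\RR)\neq\emptyset$, because $(t-\theta)/c$ is a square in $L\otimes\RR$ when $t/c$ is large and positive.

We recall why $X_\beta$ has a rational point and satisfies weak approximation. Let $\zeta_v\in X_\beta(\QQ_v)$ be given at every place $v$; we may assume that all $\zeta_v$ are invertible. Let $S$ be a finite set of places containing $\infty$, $2$ and all primes at which $a$, $\beta$ or $P$ has bad reduction. The algebras $(a,P_i(t))$ become constant on $X_\beta$. So the image of $(\zeta_v)$ under \eqref{eqn:torsor} is orthogonal to $\Br Y^c$, and some $(x,y,t)\in Y(\QQ)$ is close to it at the places of $S$.

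We claim that $(t-\theta)/\beta$ is everywhere locally a norm from $M$. This is clear above $S$ and above primes which split in $K$. If $p\notin S$ is inert, then $v_p(P(t))$ is even. If $v_p(t)<0$, it follows that $v_p(t)$ is even. If $v_p(t)\geq0$, then $t-\theta$ is a unit at all places above $p$ except at most one, where its valuation is $v_p(P(t))$. In both cases all the valuations of $(t-\theta)/\beta$ above $p$ are even, and the claim follows as $M/L$ is unramified there. The Hasse principle and weak approximation for conics over the factors of $L$ now give a solution of $t-\theta=\beta\zeta\bar\zeta$ with $\zeta\in M$ close to $\zeta_v$ for all $v\in S$.

Finally, $f$ vanishes on the plane $K\zeta$, so it has Witt index at least $2$. Theorem~\ref{thm:main} now applies.
\end{proof}

\subsection{Proof of Theorem \ref{thm:Chatelet}}
Clearly (2) implies (1). The rational points in $\Omega$ have bounded denominators, so only finitely many lie outside $Y(\RR)^+$. Thus (1) implies (3).

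Assume (3). Brauer classes are constant on $Y(\RR)^+$, so we may suppose that $t/c$ is large and positive at the real component of our adelic point. The only invertible functions on $Y_{\overline\QQ}$ are the constants. By the descent theorem \cite[Thm.~6.1.2]{Sko01}, an adelic point of such a variety which is orthogonal to the Brauer group lifts to an adelic point on some twist of any given torsor under a torus. So our point lifts to one of the torsors \eqref{eqn:torsor}. The real component of the lift shows that $\beta\zeta\bar\zeta=c$ is soluble over $\RR$.

By Proposition~\ref{prop:torsor}, the rational points are dense in the preimage of $\Omega$ in $X_\beta(\Af)$, which is open and non-empty. These points are Zariski dense in $X_\beta$, and their images give (2). \qed

\subsection{Proof of Corollary \ref{cor:cubic}}
The local conditions are clearly necessary. Conversely, choose $t_p\in\ZZ_p$ such that $P(t_p)$ is a non-zero local norm for all $p$ and a unit for almost all $p$. Choose $t_\infty\in\RR$ with $t_\infty/c$ large and positive. Here $L$ and $M$ are fields. The idele $(t_v-\theta)_v$ of $L$ has norm $(P(t_v)/c)_v$, which is killed by the quadratic character of $K/\QQ$. So the idele itself is killed by the quadratic character of $M/L$. By class field theory there are $\beta\in L^*$ and an idele $(\zeta_v)$ of $M$ with
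$$t_v-\theta=\beta\zeta_v\bar\zeta_v\quad\text{for all }v.$$
The number $c\Norm_{L/\QQ}(\beta)$ is a norm from $K$ at every place, hence globally, and Proposition~\ref{prop:torsor} applies. The open subset of $X_\beta(\Af)$ on which $\tau\in\prod_p\ZZ_p$ contains $(\zeta_p)$, so its rational points are Zariski dense. They yield infinitely many integers $t=\tau(\zeta)$, and $P(t)$ is a norm from $K$ by \eqref{eqn:torsor}. \qed

\begin{thebibliography}{99}

\bibitem{BR20} F. Balestrieri and N. Rome, Average Bateman--Horn for Kummer polynomials. arXiv:2005.11835.

\bibitem{Ber17} J. Berg, Obstructions to integral points on affine Ch\^atelet surfaces. arXiv:1710.07969.

\bibitem{Beu99} F. Beukers, Integral points on cubic surfaces. \emph{Number theory (Ottawa, 1996)}, CRM Proc. Lecture Notes \textbf{19} (1999), 25--33.

\bibitem{Bir62} B. J. Birch, Forms in many variables. \emph{Proc. Roy. Soc. Ser. A} \textbf{265} (1962), 245--263.

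\bibitem{BST22} T. Browning, E. Sofos and J. Ter\"av\"ainen, Bateman--Horn, polynomial Chowla and the Hasse principle with probability 1. arXiv:2212.10373.

\bibitem{CZ18} Q. Chen and Y. Zhu, Strong approximation over function fields. \emph{J. Algebraic Geom.} \textbf{27} (2018), 703--725.

\bibitem{CT24} J.-L. Colliot-Th\'el\`ene, Retour sur l'arithm\'etique des intersections de deux quadriques. \emph{J. reine angew. Math.} \textbf{806} (2024), 147--185.

\bibitem{CTH16} J.-L. Colliot-Th\'el\`ene and D. Harari, Approximation forte en famille. \emph{J. reine angew. Math.} \textbf{710} (2016), 173--198.

\bibitem{CTSSD87} J.-L. Colliot-Th\'el\`ene, J.-J. Sansuc and P. Swinnerton-Dyer, Intersections of two quadrics and Ch\^atelet surfaces, I and II. \emph{J. reine angew. Math.} \textbf{373} (1987), 37--107, and \textbf{374} (1987), 72--168.

\bibitem{CTX09} J.-L. Colliot-Th\'el\`ene and F. Xu, Brauer--Manin obstruction for integral points of homogeneous spaces and representation by integral quadratic forms. \emph{Compos. Math.} \textbf{145} (2009), 309--363.

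\bibitem{CV23} B. Creutz and B. Viray, Quadratic points on intersections of two quadrics. \emph{Algebra Number Theory} \textbf{17} (2023), 1411--1452.

\bibitem{GA26} B. Grechuk and J. Agbanwa, On the polynomial values represented by quadratic forms. Preprint, 2026.

\bibitem{Gun13} F. Gundlach, Integral Brauer--Manin obstructions for sums of two squares and a power. \emph{J. Lond. Math. Soc.} \textbf{88} (2013), 599--618.

\bibitem{HT01} B. Hassett and Y. Tschinkel, Density of integral points on algebraic varieties. \emph{Rational points on algebraic varieties}, Progr. Math. \textbf{199} (2001), 169--197.

\bibitem{HB18} D. R. Heath-Brown, Zeros of pairs of quadratic forms. \emph{J. reine angew. Math.} \textbf{739} (2018), 41--80.

\bibitem{HBP17} D. R. Heath-Brown and L. B. Pierce, Simultaneous integer values of pairs of quadratic forms. \emph{J. reine angew. Math.} \textbf{727} (2017), 85--143.

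\bibitem{Hoo73} C. Hooley, On the intervals between numbers that are sums of two squares, II. \emph{J. Number Theory} \textbf{5} (1973), 215--217.

\bibitem{Iye25} S. Iyer, Cubic polynomials and sums of two squares. arXiv:2510.25492.

\bibitem{LW54} S. Lang and A. Weil, Number of points of varieties in finite fields. \emph{Amer. J. Math.} \textbf{76} (1954), 819--827.

\bibitem{LMV24} J. Li, S. L. Rydin Myerson and P. Vishe, A two-dimensional delta symbol method and its application to pairs of quadratic forms. Preprint, 2024.

\bibitem{Mit18} V. Mitankin, Integral points on generalised affine Ch\^atelet surfaces. arXiv:1802.10012.

\bibitem{Mun15} R. Munshi, Pairs of quadrics in 11 variables. \emph{Compos. Math.} \textbf{151} (2015), 1189--1214.

\bibitem{Sko01} A. N. Skorobogatov, \emph{Torsors and rational points}. Cambridge University Press, 2001.

\bibitem{WXZ24} D. Wei, J. Xu and Y. Zhu, Strong approximation for the intersection of two quadrics. Preprint, 2024.

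\end{thebibliography}

\end{document}
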